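\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Poi}{{\rm Poi}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Surface area and topology of internal DLA clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C24, 60F15, 60D05}
\keywords{internal diffusion limited aggregation, surface area, holes, Betti numbers, harmonic measure, strong law of large numbers, weak convergence}

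\begin{abstract}
The cluster formed by $n$ particles in internal diffusion limited aggregation on $\Z^d$, $d\ge2$, is known to differ from a ball of radius $r\asymp n^{1/d}$ only within a shell of at most logarithmic width. This determines its surface area only up to an unbounded factor. We prove that the number of boundary edges, divided by $r^{d-1}$, converges almost surely and at a polynomial rate to a finite constant, which is strictly larger than the constant for lattice balls. The number of holes and all Betti numbers of degrees $1,\dots,d-1$ obey the same law with positive constants. More generally, the rescaled counting measure of any local boundary pattern converges to a deterministic, absolutely continuous measure on the unit sphere.

The proofs compare the cluster with smaller, locally defined clusters. By monotonicity, all errors in surface quantities can then be bounded by differences of volumes.
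\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge 2$ and $A_0:=\emptyset$. Given $A_n\subset\Z^d$, start a simple random walk at the origin and obtain $A_{n+1}$ by adding to $A_n$ the first site outside $A_n$ that the walk visits. This process, \emph{internal diffusion limited aggregation} (internal DLA), was introduced by Meakin and Deutch \cite{MD}, who asked how smooth the resulting surface is, and independently by Diaconis and Fulton \cite{DF}. Write $\kappa_d$ for the volume of the unit ball in $\R^d$, and set
$$
B_u:=\{x\in\Z^d:|x|<u\},\qquad r=r(n):=(n/\kappa_d)^{1/d}.
$$
Lawler, Bramson and Griffeath \cite{LBG} proved that the limit shape of $A_n$ is a ball, and Lawler \cite{L95} gave a polynomial bound for the deviations from $B_r$. Logarithmic bounds are due to Asselah and Gaudilli\`ere \cite{AG1,AG2} and to Jerison, Levine and Sheffield. We will use them in the following form.

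\begin{Theorem}\label{thm:JLS}\cite[Theorem 1]{JLS1}, \cite[Theorem 1]{JLS2}
For every $p>0$ there is a constant $a=a(p,d)$ such that, for all sufficiently large $n$,
$$
\PP\big(B_{r-a\log r}\subset A_n\subset B_{r+a\log r}\big)\ge 1-r^{-p}.
$$
For $d\ge3$, one may replace $\log r$ by $\sqrt{\log r}$.
\end{Theorem}

Macroscopic averages of the deviations converge to a variant of the Gaussian free field \cite{JLS3}. All these results concern the position of the surface. Here we are interested in its size and its topology. For a finite set $A\subset\Z^d$, define the \emph{surface area}
$$
\Per(A):=\#\{(x,y):x\in A,\ y\notin A,\ |x-y|=1\},
$$
and call the finite connected components of $\Z^d\setminus A$ the \emph{holes} of $A$. Theorem~\ref{thm:JLS} implies that, almost surely for large $n$,
\begin{equation}\label{eq:old}
c\,r^{d-1}\le \Per(A_n)\le C\,r^{d-1}\log r ,
\end{equation}
with $\sqrt{\log r}$ in place of $\log r$ if $d\ge3$. To our knowledge, no better bound is available. The unbounded factor cannot be removed by improving Theorem~\ref{thm:JLS}, because the maximal deviations are at least of order $\sqrt{\log r}$, see \cite{AG3}.

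Questions of this type have been studied for several other growth models. Bouch \cite{Bouch} and Damron, Hanson and Lam \cite{DHL} estimated the surface area at most times in the Eden model and in first-passage percolation. Holes and Betti numbers in these models are treated by Manin, Rold\'an and Schweinhart \cite{MRS} and by Damron, Gold, Lam and Shen \cite{DGLS}. For external DLA, Dembo and Junge \cite{DJ} showed recently that the surface area is linear in the volume. For internal DLA we ask: Which side of \eqref{eq:old} gives the correct order? Does the rescaled surface area converge? How many holes does the cluster have?

We answer these questions in all dimensions $d\ge2$. There are constants $\gamma>0$ and $p_d<\infty$ such that, almost surely,
\begin{equation}\label{eq:new}
\Per(A_n)=p_d\,r^{d-1}+O(r^{d-1-\gamma}),
\end{equation}
see Theorem~\ref{thm:per}. The constant $p_d$ is strictly larger than its counterpart $2d\kappa_{d-1}$ for the balls $B_r$. The number of holes, and more generally each Betti number of degree $1,\dots,d-1$, is asymptotic to a positive multiple of $r^{d-1}$, see Theorem~\ref{thm:betti}. These statements hold along the full sequence $n\to\infty$, without averaging over time.

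In Section~\ref{sec:local} we discuss local clusters, which are obtained by removing the particles that leave a given region. They are subsets of the true cluster. Hence the error in any local surface quantity is bounded by a multiple of the lost volume. In Section~\ref{sec:flat} we use this to compare the last stage of the growth with a model that starts from a half-space. The irregularities of the earlier cluster are frozen and released only at the end, as in the water level coupling of Levine and Silvestri \cite{LS}. In \cite{LS} the process runs on a cylinder until it has forgotten its initial state. Our last stage is much too short for that. We show instead that the irregularities act locally like a change of the initial radius, and that such a change does not affect the local surface area.

The same half-space model approximates clusters of very different sizes, with summable errors. In Section~\ref{sec:measures} this gives both the finiteness and the existence of the limit, for arbitrary local boundary quantities and in the sense of measures (Theorem~\ref{thm:main}). Section~\ref{sec:appl} contains the applications to patterns, surface area and Betti numbers.

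Unless stated otherwise, $c$, $C$ and implied constants depend only on $d$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $p$, its complement has probability at most $C_{p,d}\,r^{-p}$. The surface measure on the unit sphere $S^{d-1}$ is denoted by $\sigma$.

\section{Local clusters and local harmonic measure}\label{sec:local}

We use the stack construction of Diaconis and Fulton \cite{DF}. A \emph{configuration} is a finitely supported function $\eta:\Z^d\to\N_0$, and $|\eta|$ is its total number of particles. Every site carries an infinite stack of instructions. All instructions are independent, and each points to a uniformly chosen neighbour. A site holding at least two particles may move one of them according to its next instruction. Almost surely this procedure terminates, and by the \emph{abelian property} the result does not depend on the order of the moves. We denote the final set of occupied sites by $S(\eta)$.

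For $\Lambda\subset\Z^d$, the \emph{local cluster} $S_\Lambda(\eta)\subset\Lambda$ is defined in the same way, except that we start from $\eta|_\Lambda$ and remove each particle that leaves $\Lambda$. Here only $\eta|_\Lambda$ needs to be finitely supported. The following standard facts will be used throughout.

\begin{enumerate}
\item[(S1)] For fixed stacks, $S_\Lambda(\eta)$ is increasing in $\eta$ and in $\Lambda$. One additional particle adds at most one site, and $|S(\eta)|=|\eta|$.
\item[(S2)] The set $S(\eta+\eta')$ has the law of $S(\ind{D}+\eta')$, where $D$ is an independent copy of $S(\eta)$. If $U'\subset U$, the law of $S(\ind{U}+\eta)$ is unchanged when each particle of $\eta$ is first moved along an independent random walk until it is outside $U'$. Given $A_k=A$, the set $A_{k+j}$ has the law of $S(\ind{A}+j\delta_0)$.
\end{enumerate}

Indeed, (S1) follows from the abelian property because occupied sites stay occupied. For (S2), make the indicated moves first and note that the unused instructions are again independent and uniform. Random configurations are always taken independent of the stacks.

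We write $\Poi(I)$ for a configuration with independent Poisson numbers of particles with means $I(z)$. The configurations $\Poi(I)$ and $\Poi(I')$ can be coupled at expected $\ell^1$-distance $\sum_z|I(z)-I'(z)|$. For $\nu\in S^{d-1}$ and $b\in\R$, let
$$
H(\nu,b):=\{x\in\Z^d:x\cdot\nu<b\}.
$$
The next statement is a form of the gambler's ruin estimate.

\begin{Lemma}\label{lem:escape}
Let $x\in H(\nu,b)$, $t:=b-x\cdot\nu$ and $u\ge1$. The probability that a simple random walk from $x$ reaches distance $u$ from $x$ no later than it leaves $H(\nu,b)$ is at most $C(t+1)/u$.
\end{Lemma}

\begin{proof}
We may assume $t<u$. The depth $Z_k:=b-X_k\cdot\nu$ of the walk is a martingale whose increments are bounded by $1$ and have variance $1/d$. Let $T$ be its exit time from $(0,u)$. Optional stopping gives $\PP(Z_T\ge u)\le(t+1)/u$, and then $\E T\le d\,\E Z_T^2\le C(t+1)u$. Since $|X_k-x|^2-k$ is a martingale, the walk reaches distance $u$ by time $T$ with probability at most $\E T/u^2$.
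\end{proof}

We can now bound the volume that is lost by passing to local clusters.

\begin{Lemma}\label{lem:local}
Let $1\le t<a$. Let $U$ be a finite set and $\zeta$ a configuration supported in $B_a\setminus B_{a-t}$, both possibly random, and put $\eta:=\ind{U}+\zeta$. Let $\mathcal P$ be a partition of $\Z^d$, and let $\delta(z)$ be the distance from $z$ to the complement of its class. Then
$$
\E\Big|S(\eta)\setminus\bigcup_{P\in\mathcal P}S_P(\eta)\Big|
\le C\sum_z\E\zeta(z)\min\Big\{1,\frac{t}{\delta(z)}\Big\}
+\E\big[\,|\zeta|\,;\,S(\eta)\not\subset B_a\big].
$$
\end{Lemma}

\begin{proof}
The sets $S_P(\eta)$ are disjoint subsets of $S(\eta)$. So the left side is the expected number of removed particles. Regard the particles of $U$ as settled and release those of $\zeta$ one at a time. Each follows a simple random walk until it settles or leaves its class.

All sites visited by a particle before its removal belong to $S(\eta)$. Thus, if $S(\eta)\subset B_a$ and a particle from $z$ is removed, its walk has reached distance $\delta(z)$ no later than it has left $B_a\subset H(z/|z|,a)$. Now apply Lemma~\ref{lem:escape}.
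\end{proof}

{\bf Harmonic measure.}
Let $\partial U$ be the set of sites outside $U$ that have a neighbour in $U$. Let $G_U$ be the Green function of the walk killed on leaving $U$, and let $\omega_R(y,z)$ be the probability that the walk from $y\in B_R$ leaves $B_R$ at $z$. Thus
\begin{equation}\label{eq:last}
\omega_R(y,z)=\frac1{2d}\sum_{x\sim z}G_{B_R}(y,x),\qquad z\in\partial B_R.
\end{equation}
Let $\Gamma$ be the multiple of $|x|^{2-d}$, or of $\log|x|$ if $d=2$, whose Laplacian in $\R^d$ is $-2d\,\delta_0$. By \cite[Theorems 4.3.1 and 4.4.4]{LL}, there is a function $g$ on $\Z^d$ with
\begin{equation}\label{eq:g}
\frac1{2d}\sum_{y\sim x}\big(g(y)-g(x)\big)=-\delta_0(x),\qquad g(x)=\Gamma(x)+O(|x|^{-d}).
\end{equation}

We normalize the harmonic measure from the origin by
$$
v_R:=\tfrac12\kappa_dR^{d-1}G_{B_R}(0,\cdot),\qquad h_R:=d\kappa_dR^{d-1}\omega_R(0,\cdot),
$$
so that $h_R(z)=\sum_{x\sim z}v_R(x)$ on $\partial B_R$. We have $G_{B_R}(0,x)=g(x)-\E_xg(X_\tau)$, where $\tau$ is the exit time from $B_R$. Hence \eqref{eq:g} gives, for large $R$,
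\begin{equation}\label{eq:v}
v_R(x)=(R-|x|)_++O(1)\quad\text{for }|x|\ge R-\sqrt R,\qquad\text{and so}\quad h_R\le C.
\end{equation}

For a half-space $H=H(\nu,b)$ with exit time $\tau$, put $v_{\nu,b}(x):=\E_x[(X_\tau-x)\cdot\nu]$. This function is harmonic in $H$, vanishes off $H$, and equals $(b-x\cdot\nu)_++O(1)$. Let $h_{\nu,b}(z):=\sum_{x\sim z}v_{\nu,b}(x)$ for $z\in\partial H$, and $h_{\nu,b}(z):=0$ otherwise. Finally, let
$$
P_R(y,\xi):=\frac{R^2-|y|^2}{d\kappa_dR\,|y-\xi|^d},\qquad |y|<R=|\xi|,
$$
be the Poisson kernel of the Euclidean ball.

\begin{Proposition}\label{prop:harm}
Let $s,m\le\sqrt R/4$ be sufficiently large.
\begin{enumerate}
\item[(i)] Let $x\in\Z^d$. Suppose that $B_R-x$ and $H(\nu,b)$ agree on $B_{2s}$, and that $R-|x+y|$ and $b-y\cdot\nu$ differ by at most $1$ for all $y\in B_{2s}$. Then
$$
|h_R(x+z)-h_{\nu,b}(z)|\le C/s\qquad\text{for all }z\in B_{s/2}.
$$
\item[(ii)] Let $y\in\Z^d$ satisfy $m/2\le R-|y|\le2m$. Let $z\in\partial B_R$, and let $\xi\in\R^d$ satisfy $|\xi|=R$ and $|\xi-z|\le\sqrt m$. Then
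$$
|\omega_R(y,z)-P_R(y,\xi)\,h_R(z)|\le Cm^{1/2-d}.
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $U$ be a lattice ball or half-space, $z\in\partial U$ and $u\ge2$. Suppose that $F$ vanishes off $U$, is harmonic at the sites of $U$ within distance $u$ of $z$, and satisfies $|F|\le1$ within distance $u+1$ of $z$. The set $U$ lies in a half-space in which the neighbours of $z$ have depth at most $1$. So optional stopping and Lemma~\ref{lem:escape} give
\begin{equation}\label{eq:flux}
\Big|\sum_{x\sim z}F(x)\Big|\le C/u.
\end{equation}
Only the values of $F$ within distance $u+1$ of $z$ are used here.

(i) Both terms vanish unless $z\in\partial H(\nu,b)$. In that case apply \eqref{eq:flux} with $u=s$ to $v_R(x+\cdot)-v_{\nu,b}$, which is $O(1)$ in the relevant region by \eqref{eq:v}.

(ii) We use an image charge at a lattice point, as in \cite[Section 2]{JLS2}. Let $y^*:=R^2y/|y|^2$. For a suitable constant $c_0=c_0(y,R)$, the function
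$$
\mathcal G(x):=\Gamma(x-y)-(R/|y|)^{d-2}\,\Gamma(x-y^*)+c_0
$$
vanishes on the sphere of radius $R$ and has inward normal derivative $2dP_R(y,\cdot)$ there. At distance at least $m/4$ from $y$ and $y^*$, its first and second derivatives are $O(m^{1-d})$ and $O(m^{-d})$, respectively.

Replace $\Gamma$ by $g$ and $y^*$ by a nearest lattice point. In the region just described, this changes $\mathcal G$ by $O(m^{1-d})$. The difference between the new function and $G_{B_R}(y,\cdot)$ is harmonic in $B_R$ and is $O(m^{1-d})$ on $\partial B_R$, hence on all of $B_R$. Taylor expansion at $\xi$ now gives
$$
\frac1{2d}G_{B_R}(y,x)=P_R(y,\xi)(R-|x|)_++O(m^{1-d}),\qquad |x-z|\le\sqrt m+1.
$$
Since $P_R(y,\xi)\le Cm^{1-d}$, it follows from \eqref{eq:v} that $\frac1{2d}G_{B_R}(y,\cdot)-P_R(y,\xi)v_R$ is $O(m^{1-d})$ at these sites. Apply \eqref{eq:flux} with $u=\sqrt m$ and use \eqref{eq:last}.
\end{proof}

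\section{Relations between spherical and flat growth}\label{sec:flat}

Let $K\in\N$ and $W:=[-K,K]^d\cap\Z^d$. A real function $f$ on the subsets of $\Z^d$ is a \emph{boundary function of range $K$} if $f(A)$ depends only on $A\cap W$ and vanishes whenever $A\cap W$ is $\emptyset$ or $W$. In this section we fix such a function with $|f|\le1$.

Let $w\ge dK$ be a power of $2$ that exceeds a sufficiently large dimensional constant. We use the scales
\begin{equation}\label{eq:scales}
\ell:=w^{21},\qquad m:=\ell^{2d},\qquad L:=m^3,\qquad s:=m^{3d+2}.
\end{equation}
Put $M:=168d^2(3d+2)$, so that $s^{4d}=w^M$. We consider any $n$ with
\begin{equation}\label{eq:range}
w^M\le r\le w^{2M},
\end{equation}
and set $r_0:=r-m$ and $n_0:=\lfloor\kappa_dr_0^d\rfloor$.

The \emph{flat model} adds $m$ particles per unit area to a half-space inside the box $\Lambda:=[-2L,2L]^d\cap\Z^d$. With $I:=[-m-7w,-m+7w]$, define
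\begin{equation}\label{eq:Phi}
\Psi(\nu,b):=\E f\Big(S_\Lambda\big(\ind{H(\nu,b)}+\Poi(m\,h_{\nu,b})\big)\Big),\qquad
\Phi^w(\nu):=\int_I\Psi(\nu,b)\,db.
\end{equation}
Note that $|\Phi^w|\le14w$ and that $\Phi^w$ does not depend on $n$.

Choose any integer $J$ with $\ell\le r/J\le2^{22}\ell$, and divide each facet of $[-1,1]^d$ into $J^{d-1}$ congruent cubes. Radial projection yields a partition of $S^{d-1}$ into Borel sets $\hat Q$, where common boundaries are assigned in some fixed way. The \emph{cell} $Q$ consists of the sites $x$ with $x/|x|\in\hat Q$. The origin is added to one of the cells. Put $a_Q:=r^{d-1}\sigma(\hat Q)$.

There are $O((r/\ell)^{d-1})$ cells. For $r/2\le u\le2r$ and $t\ge1$,
\begin{equation}\label{eq:count}
\begin{gathered}
\text{$Q\cap(B_{u+1}\setminus B_u)$ contains at most $C\ell^{d-1}$ sites, and at most}\\
\text{$Ct\ell^{d-2}$ of them are within distance $t$ of another cell.}
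\end{gathered}
\end{equation}
For a finite set $A$, let
$$
F_Q(A):=\sum_{x:\,x+W\subset Q}f(A-x).
$$
These local surface quantities are Lipschitz with respect to volume:
\begin{equation}\label{eq:lip}
|F_Q(A)-F_Q(A')|\le2|W|\,|(A\triangle A')\cap Q|.
\end{equation}

The aim of this section is the following comparison.

\begin{Theorem}\label{thm:compare}
For every set $A$ with $B_{r_0-w}\subset A\subset B_{r_0+w}$,
$$
\sum_Q\sup_{\nu\in\hat Q}\Big|\E F_Q\big(S(\ind{A}+(n-n_0)\delta_0)\big)-a_Q\Phi^w(\nu)\Big|\le C|W|\,r^{d-1}w^{-1}.
$$
\end{Theorem}

We first prove this, with a better error term, when $A$ is a ball. We then show that in each cell a general set $A$ can be replaced by a ball whose radius depends on the cell.

Both steps require counting lattice points in thin shells. Globally we use the classical estimate $|B_u|=\kappa_du^d+O(u^{d-2+2/(d+1)})$, see e.g.\ \cite{Hlawka}, in the weaker form
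\begin{equation}\label{eq:landau}
|B_u|=\kappa_du^d+O(u^{d-4/3}).
\end{equation}
Within a single cell, directions close to rational ones have to be excluded.

\begin{Lemma}\label{lem:equi}
All but a fraction $O(\ell^{-1/3})$ of the cells are \emph{good} in the following sense: for all $|u-r|\le2m$ and $0<\eps\le1$,
$$
|Q\cap(B_{u+\eps}\setminus B_u)|=\eps\,a_Q+O(\ell^{d-4/3}).
$$
\end{Lemma}

\begin{proof}
By symmetry, consider a cell belonging to the facet $x_d=1$. Let $\alpha$ be the first coordinate of the centre of its cube. By Dirichlet's theorem there is a reduced fraction $p/q$ with $q\le\ell^{2/3}$ and $|\alpha-p/q|\le q^{-1}\ell^{-2/3}\le q^{-2}$. The numbers $\alpha\in[-1,1]$ that admit such a fraction with $q<\ell^{1/3}$ lie in $O(\ell^{2/3})$ intervals of total length $O(\ell^{-1/3})$. The possible values of $\alpha$ have spacing $2/J$, and $J\ge\ell$. So these intervals account for a fraction $O(\ell^{-1/3})$ of the cells. We show that the remaining cells, for which $q\ge\ell^{1/3}$, are good.

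Let $\Omega\subset\R^{d-1}$ be the orthogonal projection of $u\hat Q$, and let $\chi_u(x'):=\sqrt{u^2-|x'|^2}$. Up to an error $O(\ell^{d-2})$, the number in question is
$$
\sum_{x'\in\Omega\cap\Z^{d-1}}\big(\lceil\chi_{u+\eps}(x')\rceil-\lceil\chi_u(x')\rceil\big).
$$
Write $\lceil t\rceil=t+\frac12+\psi(t)$, where $\psi$ has period $1$, mean zero and bounded variation over a period. We have $\chi_{u+\eps}-\chi_u=\eps u/\chi_u+O(1/r)$, and $u/\chi_u$ is the area element of the sphere. Hence the terms without $\psi$ sum to $\eps a_Q+O(\ell^{d-2})$.

Let $\chi$ be $\chi_u$ or $\chi_{u+\eps}$. Then $\partial_1\chi=-\alpha+O(\ell/r)$ on the convex hull of $\Omega$. On a block of $q$ consecutive sites in the first coordinate direction, the values of $\chi$ modulo $1$ therefore differ by $O(1/q)$ from $q$ equally spaced points. So the sum of $\psi\circ\chi$ over the block is $O(1)$. All but $O(q\ell^{d-2})$ sites of $\Omega\cap\Z^{d-1}$ can be divided into such blocks. The terms with $\psi$ thus contribute $O(\ell^{d-1}/q+q\ell^{d-2})=O(\ell^{d-4/3})$.
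\end{proof}

Let $N$ be a Poisson variable with mean $n-n_0=d\kappa_dr^{d-1}m\,(1+O(m/r))$, and let
$$
D_R:=S(\ind{B_R}+N\delta_0),\qquad r_0-w\le R\le r_0+w+1.
$$
For each such $R$ we have, w.o.p.,
\begin{equation}\label{eq:shell}
B_{r-4w}\subset D_R\subset B_{r+4w}.
\end{equation}
To see this, let $n_\pm:=\lfloor\kappa_d(R\pm w)^d\rfloor$. By \eqref{eq:range}, $w$ is at least a fixed power of $r$. So Theorem~\ref{thm:JLS} gives $A_{n_-}\subset B_R\subset A_{n_+}$ w.o.p. By (S1) and (S2), $D_R$ then lies between two sets with the laws of $A_{n_-+N}$ and $A_{n_++N}$. W.o.p.\ we have $|N-\E N|\le r^{d-1}$, in which case $r(n_\pm+N)=r+(R-r_0)\pm w+O(1)$. A second application of Theorem~\ref{thm:JLS} proves \eqref{eq:shell}.

All clusters in this section have at most $2n+N$ sites. By \eqref{eq:lip} and the Cauchy--Schwarz inequality, the failure of an event of overwhelming probability therefore contributes only $O(|W|)$ to the sums of expectations below.

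\begin{Proposition}\label{prop:ball}
For $|R-r_0|\le w$,
$$
\sum_Q\sup_{\nu\in\hat Q}\big|\E F_Q(D_R)-a_Q\Phi^w(\nu)\big|\le C|W|\,r^{d-1}w^{-3}.
$$
\end{Proposition}

\begin{proof}
Put $\eps:=w^{-3}$. We make a sequence of replacements. Call a replacement \emph{admissible} if its errors, maximized over $\nu\in\hat Q$ and summed over $Q$, amount to $O(|W|\eps r^{d-1})$.

\emph{Step 1: averaging the radius.}
For $R'\in[R,R+\eps]$, (S1) and \eqref{eq:landau} give $D_R\subset D_{R'}$ and $|D_{R'}\setminus D_R|=|B_{R'}\setminus B_R|\le C\eps r^{d-1}$. By \eqref{eq:lip}, it is admissible to replace $\E F_Q(D_R)$ by $\E F_Q(D_{R'})$.

On the event \eqref{eq:shell} for $R'$, we have $f(D_{R'}-x)=0$ unless $\big||x|-r\big|\le5w$. All such sites belong to
$$
X_{R'}:=\{x\in\Z^d:R'-|x|\in I\}.
$$
By \eqref{eq:count}, this set has $O(wr^{d-1})$ elements, and for only $O(w^2r^{d-1}/\ell)$ of them does $x+W$ meet two cells. It is therefore admissible to replace $\E F_Q(D_R)$ by
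\begin{equation}\label{eq:step1}
\frac1\eps\int_R^{R+\eps}\sum_{x\in Q\cap X_{R'}}\E f(D_{R'}-x)\,dR'.
\end{equation}

\emph{Step 2: passing to local clusters.}
Fix $R'$. By (S2), $D_{R'}$ has the law of $S(\eta)$, where
$$
\eta:=\ind{B_{R'}}+\Poi(m'h_{R'}),\qquad m'=m\,(1+O(m/r)).
$$
Let $\mathcal P$ be a uniformly shifted grid of cubes of side $L$. Apply Lemma~\ref{lem:local} with $a=r+4w$ and $t=2m$. The mean of $\min\{1,t/\delta(z)\}$ over the shifts is $O(m\log L/L)$. Hence
$$
\E\Big|S(\eta)\setminus\bigcup_{P\in\mathcal P}S_P(\eta)\Big|\le Cr^{d-1}m^2\,\frac{\log L}{L}\le\eps r^{d-1}.
$$
Every cube $P$ that meets $x+W$ lies in $x+\Lambda$, and then $S_P(\eta)\subset S_{x+\Lambda}(\eta)\subset S(\eta)$. So the expected number of $x$ for which $S(\eta)$ and $S_{x+\Lambda}(\eta)$ differ on $x+W$ is at most $|W|\eps r^{d-1}$. Thus it is admissible to replace $D_{R'}$ by $S_{x+\Lambda}(\eta)$ in \eqref{eq:step1}.

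\emph{Step 3: passing to a half-space.}
Call $x\in X_{R'}$ \emph{regular} if $\big||x+y|-R'\big|>r^{-1/2}$ for all $y\in B_{2s}$. By \eqref{eq:landau}, the number of irregular sites is $O(s^dr^{d-4/3})$, which is $O(\eps r^{d-1})$ because $s^d\le r^{1/4}$.

Let $x\in Q$ be regular, let $\nu\in\hat Q$, and put $b:=R'-|x|$. Since $\nu=x/|x|+O(\ell/r)$,
$$
R'-|x+y|=b-y\cdot\nu+O(s^2/r),\qquad y\in B_{2s}.
$$
The error is smaller than $r^{-1/2}$. So $B_{R'}-x$ and $H(\nu,b)$ agree on $B_{2s}$, and Proposition~\ref{prop:harm}(i) applies. On $\Lambda$, the law of $\eta(x+\cdot)$ is therefore within total variation distance $O(L^dm/s)=O(1/m)$ of the law of the configuration in \eqref{eq:Phi}. Consequently
$$
\E f\big(S_{x+\Lambda}(\eta)-x\big)=\Psi(\nu,R'-|x|)+O(1/m),
$$
uniformly in $\nu\in\hat Q$, and this replacement is admissible too.

\emph{Step 4: counting.}
The expression \eqref{eq:step1} has now become
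$$
\frac1\eps\int_R^{R+\eps}\sum_{x\in Q\cap X_{R'}}\Psi(\nu,R'-|x|)\,dR'
=\int_I\Psi(\nu,b)\,\frac{|Q\cap(B_{R-b+\eps}\setminus B_{R-b})|}{\eps}\,db.
$$
By Lemma~\ref{lem:equi} and \eqref{eq:count}, this differs from $a_Q\Phi^w(\nu)$ by $O(w\eps^{-1}\ell^{d-4/3})$ if $Q$ is good, and by $O(w\eps^{-1}\ell^{d-1})$ otherwise. The total error is $O(w^4\ell^{-1/3}r^{d-1})=O(\eps r^{d-1})$.
\end{proof}

We turn to general initial sets. Put
$$
D:=D_{r_0-w},\qquad\rho:=r-4w,\qquad Y_*:=B_{r_0+w}\setminus B_{r_0-w}.
$$
Choose a point $\xi_Q\in\rho\hat Q$ for each cell. For $Y\subset Y_*$ and $\lambda\ge0$, define
$$
\lambda_Q(Y):=\sum_{y\in Y}P_\rho(y,\xi_Q),\qquad
T_Q(\lambda):=\E F_Q\Big(S_Q\big(\ind{D}+\Poi(\lambda h_\rho)\big)\Big).
$$
By (S1), \eqref{eq:v}, \eqref{eq:count} and \eqref{eq:lip},
\begin{equation}\label{eq:T}
|T_Q(\lambda)-T_Q(\lambda')|\le C|W|\ell^{d-1}|\lambda-\lambda'|.
\end{equation}
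Every $y\in Y_*$ satisfies $m/2\le\rho-|y|\le m$. If $y$ lies in the cell $Q'$, it follows that
\begin{equation}\label{eq:kernel}
P_\rho(y,\xi_Q)\le\pi(Q,Q'):=\frac{Cm}{(m+|\xi_Q-\xi_{Q'}|)^d},\qquad\text{and}\quad\sum_{Q'}\pi(Q,Q')\le C\ell^{1-d}.
\end{equation}
In particular, $\lambda_Q(Y)\le Cw$ by \eqref{eq:count}. The next statement says that a set $Y$ of additional particles influences the cell $Q$ essentially only through the number $\lambda_Q(Y)$.

\begin{Proposition}\label{prop:extra}
For every $Y\subset Y_*$,
$$
\sum_Q\Big|\E F_Q\big(S(\ind{D}+\ind{Y})\big)-T_Q(\lambda_Q(Y))\Big|\le C|W|\,r^{d-1}w^{-3}.
$$
\end{Proposition}

\begin{proof}
Run independent walks from the sites of $Y$ until they leave $B_\rho$, and let $\zeta$ be the configuration of their exit points. W.o.p.\ we have $B_\rho\subset D$, so by (S2) we may replace $\ind{Y}$ by $\zeta$. Moreover $S(\ind{D}+\zeta)\subset B_{r+4w}$ w.o.p., because $S(\ind{D}+\ind{Y})$ is contained in $S(\ind{D}+\ind{Y_*})$, which has the law of $D_{r_0+w}$.

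Write $Q(z)$ for the cell containing $z$. We claim that, for each $y\in Y_*$,
$$
\sum_{z\in\partial B_\rho}\big|\omega_\rho(y,z)-P_\rho(y,\xi_{Q(z)})h_\rho(z)\big|\le C/\ell.
$$
By Proposition~\ref{prop:harm}(ii), the sites with $|z-y|\le m\ell$ contribute $O((m\ell)^{d-1}m^{1/2-d})=O(1/\ell)$. The remaining sites have $\omega_\rho(y,\cdot)$-measure $O(1/\ell)$ by Lemma~\ref{lem:escape}. At these sites the second term is at most $Cm|z-y|^{-d}$, which also sums to $O(1/\ell)$. This proves the claim. Summing over $y\in Y$ gives
\begin{equation}\label{eq:intensity}
\sum_z\big|\E\zeta(z)-\lambda_{Q(z)}(Y)h_\rho(z)\big|\le Cwr^{d-1}/\ell.
\end{equation}

Apply Lemma~\ref{lem:local} to the partition into cells, with $a=r+4w$ and $t=8w$. From \eqref{eq:intensity}, the bound $\lambda_Q(Y)h_\rho\le Cw$ and \eqref{eq:count}, we obtain
\begin{equation}\label{eq:lost}
\E\Big|S(\ind{D}+\zeta)\setminus\bigcup_QS_Q(\ind{D}+\zeta)\Big|\le Cw^2r^{d-1}\frac{\log\ell}{\ell}.
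\end{equation}

It remains to make $\zeta|_Q$ Poisson, which can be done separately for each cell. The walk from $y$ ends in $Q$ with probability $p_{y,Q}\le C(\ell/m)^{d-1}\le C/\ell$, by Proposition~\ref{prop:harm}(ii). A Bernoulli and a Poisson variable with the same mean $p$ can be coupled at expected distance at most $p^2$. Hence $\zeta|_Q$ can be coupled with a Poisson configuration of the same intensity at expected $\ell^1$-distance at most $\sum_yp_{y,Q}^2$. The sum of these bounds over $Q$ is $O(|Y|/\ell)=O(wr^{d-1}/\ell)$. By \eqref{eq:intensity}, changing the intensities to $\lambda_Q(Y)h_\rho$ has a cost of the same order. Together with \eqref{eq:lost}, (S1) and \eqref{eq:lip}, this proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Since $\E|N-\E N|\le(Cmr^{d-1})^{1/2}\le r^{d-1}/w$, we may replace $n-n_0$ by $N$, using (S1) and \eqref{eq:lip}. By (S2), the cluster then has the law of $S(\ind{D}+\ind{Y})$ with $Y:=A\setminus B_{r_0-w}\subset Y_*$.

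For $j=0,\dots,2w^2$, let $R_j:=r_0-w+j/w$ and $Y_j:=B_{R_j}\setminus B_{r_0-w}$. Then $S(\ind{D}+\ind{Y_j})$ has the law of $D_{R_j}$. Applying Propositions~\ref{prop:ball} and \ref{prop:extra} for each $j$ and summing over $j$, we get
\begin{equation}\label{eq:net}
\sum_Q\max_j\sup_{\nu\in\hat Q}\big|T_Q(\lambda_Q(Y_j))-a_Q\Phi^w(\nu)\big|\le C|W|\,r^{d-1}w^{-1}.
\end{equation}

The set $Y_{j+1}\setminus Y_j$ has $O(\ell^{d-1}/w)$ sites in a good cell and $O(\ell^{d-1})$ sites in any cell. So \eqref{eq:kernel} gives
$$
\lambda_Q(Y_{j+1})-\lambda_Q(Y_j)\le\Delta_Q:=\frac Cw+C\ell^{d-1}\sum_{Q'\text{ not good}}\pi(Q,Q').
$$
By the symmetry of $\pi$ and Lemma~\ref{lem:equi},
$$
\sum_Q\ell^{d-1}\Delta_Q\le Cr^{d-1}(w^{-1}+\ell^{-1/3})\le Cr^{d-1}w^{-1}.
$$
The numbers $\lambda_Q(Y_j)$ increase from $0$ to $\lambda_Q(Y_*)\ge\lambda_Q(Y)$. Hence for each $Q$ there is a $j$ with $|\lambda_Q(Y)-\lambda_Q(Y_j)|\le\Delta_Q$. The theorem now follows from Proposition~\ref{prop:extra} for $Y$, together with \eqref{eq:T} and \eqref{eq:net}.
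\end{proof}

\section{Convergence as measures}\label{sec:measures}

For a boundary function $f$, consider the random signed measure on $S^{d-1}$ given by
$$
\mu_n^f:=\frac1{r^{d-1}}\sum_{x\ne0}f(A_n-x)\,\delta_{x/|x|}.
$$
Put $\gamma:=1/M$, with $M$ as in Section~\ref{sec:flat}.

\begin{Theorem}\label{thm:main}
Let $d\ge2$. For every boundary function $f$ there is a deterministic function $\Phi_f\in L^1(\sigma)$ such that, almost surely, $\mu_n^f$ converges weakly to $\Phi_f\,\sigma$ as $n\to\infty$.

More precisely, suppose that $|f|\le1$ and that $f$ has range $K\le r^\gamma/(2d)$. Let $\varphi:S^{d-1}\to[-1,1]$ be $1$-Lipschitz. Then, w.o.p.,
\begin{equation}\label{eq:main}
\Big|\int\varphi\,d\mu_n^f-\int\varphi\,\Phi_f\,d\sigma\Big|\le CK^dr^{-\gamma}.
\end{equation}
\end{Theorem}

\begin{proof}
We may assume $|f|\le1$. First we construct $\Phi_f$. By Theorem~\ref{thm:JLS}, the set $A_{n_0}$ satisfies the hypothesis of Theorem~\ref{thm:compare} w.o.p. Taking expectations gives
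\begin{equation}\label{eq:mean}
\sum_Q\int_{\hat Q}\Big|\frac{\E F_Q(A_n)}{a_Q}-\Phi^w\Big|\,d\sigma\le\frac{C|W|}{w}.
\end{equation}
Choose $n$ with $(2w)^M\le r\le w^{2M}$, and $J$ with $2^{21}\ell\le r/J\le2^{22}\ell$. These choices are allowed both for $w$ and for $2w$. So \eqref{eq:mean} holds for $\Phi^w$ and for $\Phi^{2w}$ with the same cluster and the same cells, and therefore
$$
\|\Phi^w-\Phi^{2w}\|_{L^1(\sigma)}\le C|W|/w.
$$
Hence $\Phi^w$ converges in $L^1(\sigma)$ as $w\to\infty$ through the powers of $2$. Its limit $\Phi_f$ satisfies
\begin{equation}\label{eq:cauchy}
\|\Phi^w-\Phi_f\|_{L^1(\sigma)}\le C|W|/w.
\end{equation}

To prove \eqref{eq:main}, let $n$ be large and let $w$ be the largest power of $2$ not exceeding $r^\gamma$. Then \eqref{eq:range} holds and $w\ge dK$. Choose $\nu_Q\in\hat Q$ and put
$$
Z:=\sum_Q\varphi(\nu_Q)F_Q(A_n).
$$
W.o.p.\ only sites with $\big||x|-r\big|\le2w$ contribute to $\mu^f_n$. In this case \eqref{eq:count} gives
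\begin{equation}\label{eq:Z1}
\Big|\int\varphi\,d\mu_n^f-r^{1-d}Z\Big|\le C\Big(\frac{w^2}\ell+\frac{w\ell}r\Big)\le\frac Cw.
\end{equation}
By Theorem~\ref{thm:compare} and $|\Phi^w|\le14w$, we also have, w.o.p.,
\begin{equation}\label{eq:Z2}
\Big|r^{1-d}\,\E[Z\mid A_{n_0}]-\int\varphi\,\Phi^w\,d\sigma\Big|\le\frac{C|W|}w.
\end{equation}

Given $A_{n_0}$, the set $A_n$ is a function of $n-n_0$ independent infinite walks. For a fixed walk, the operation of adding its exit point to a set preserves inclusions. Indeed, if $U\subset U'$, then the exit point from $U$ either lies in $U'$ or is the exit point from $U'$. It follows that omitting one walk removes exactly one site from $A_n$. Changing one walk thus alters at most two sites, and by \eqref{eq:lip} it changes $Z$ by at most $4|W|$. The bounded differences inequality \cite{McD} yields
\begin{equation}\label{eq:Z3}
\PP\Big(\big|Z-\E[Z\mid A_{n_0}]\big|>\frac{|W|r^{d-1}}w\Big)\le2\exp\Big(-\frac{c\,r^{d-1}}{mw^2}\Big)\le2e^{-c\sqrt r}.
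\end{equation}
Combining \eqref{eq:cauchy}--\eqref{eq:Z3} proves \eqref{eq:main}.

By the Borel--Cantelli lemma, almost surely $\int\varphi\,d\mu^f_n\to\int\varphi\,\Phi_f\,d\sigma$ for all $\varphi$ in a countable family of Lipschitz functions that is dense in $C(S^{d-1})$. The same statement for $|f|$ and $\varphi=1$ shows that the total variations of the measures $\mu_n^f$ are almost surely bounded. Weak convergence follows.
\end{proof}

The total variation of $\mu_n^f$ is always at most $C\|f\|_\infty K^dr$. So \eqref{eq:main} also implies that, for every Lipschitz function $\varphi$,
\begin{equation}\label{eq:expect}
\lim_{n\to\infty}\E\int\varphi\,d\mu_n^f=\int\varphi\,\Phi_f\,d\sigma.
\end{equation}

\section{Applications}\label{sec:appl}

Theorem~\ref{thm:main} does not say whether a given limit vanishes. We settle this for a class of patterns, and then treat the quantities from the introduction.

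\medskip
{\bf Patterns.}
Call $V\subsetneq W=[-K,K]^d\cap\Z^d$ an \emph{enclosing pattern} if $V$ is connected and contains every site of $W$ that has a neighbour outside $W$. Then $f_V(A):=\ind{\{A\cap W=V\}}$ is a boundary function. As for the Eden model in \cite{MRS}, a pattern can be created by prescribing finitely many local random choices. We also have to show that it survives the arrival of order $r^{d-1}$ further particles.

\begin{Proposition}\label{prop:pattern}
For every enclosing pattern $V$, the density $\Phi_{f_V}$ is positive $\sigma$-almost everywhere.
\end{Proposition}

\begin{proof}
In this proof, constants may depend on $V$ and $K$. Let $u$ be large, and consider the sites $x\in B_{2u}\setminus B_u$. Let $T_x$ be the first time at which $x+V$ is fully occupied. Let $\mathcal E_x$ be the event that $x+(W\setminus V)$ is still vacant at that time.

Suppose that the first $k_0$ instructions at each site of $x+V$ run cyclically through its neighbours in $x+V$. If a site is left $2dj$ times under these instructions, then each of these neighbours is entered at least $j$ times. Since $V$ is connected, a particle following the instructions finds a vacant site of $x+V$, if there is one, within a bounded number of steps. For a sufficiently large constant $k_0$, every particle that enters $x+W$ up to time $T_x$ therefore settles in $x+V$. Hence $\PP(\mathcal E_x)\ge p:=(2d)^{-k_0|V|}$.

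For a site $y$, let $U(y)$ be the cluster just before $y$ is added. Let $\theta(y)$ be the probability that a walk from the origin leaves $U(y)$ at $y$. For $y\ne0$, the strong Markov property and the symmetry of the Green function give a discrete form of Hadamard's variational formula:
\begin{equation}\label{eq:hadamard}
G_{U(y)\cup\{y\}}(0,0)-G_{U(y)}(0,0)=\theta(y)\,G_{U(y)\cup\{y\}}(0,y)\ge\theta(y)^2.
\end{equation}
Put $n_1:=\lfloor\kappa_d(u/2)^d\rfloor$ and $n_2:=\lfloor\kappa_d(3u)^d\rfloor$. With probability tending to one,
\begin{equation}\label{eq:annulus}
B_{u/4}\subset A_{n_1}\subset B_{3u/4}\qquad\text{and}\qquad B_{5u/2}\subset A_{n_2}\subset B_{4u}.
\end{equation}
On this event all the windows $x+W$ lie in $A_{n_2}\setminus A_{n_1}$. Summing \eqref{eq:hadamard} and using \eqref{eq:g}, we get
$$
\sum_{y\in A_{n_2}\setminus A_{n_1}}\theta(y)^2\le G_{B_{4u}}(0,0)-G_{B_{u/4}}(0,0)\le Cu^{2-d}.
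$$
Given $\Theta>0$, call $y$ \emph{heavy} if $\theta(y)>\Theta u^{1-d}$, and \emph{light} otherwise. On the event \eqref{eq:annulus}, at most $Cu^d/\Theta^2$ of the windows contain a heavy site.

Given the past, the probability that a fixed site is added in the next step and is light is at most $\Theta u^{1-d}$. Let $k:=\lfloor u^{d-1}/(2|W|\Theta)\rfloor$. Since $T_x$ is a stopping time for $(A_n)$, the following event has probability at least $p/2$: the event $\mathcal E_x$ occurs, and no light site of $x+W$ is added in the $k$ steps after $T_x$. If in addition $x+W$ has no heavy site and \eqref{eq:annulus} holds, then $f_V(A_n-x)=1$ for at least $k$ values of $n\in[n_1,n_2]$.

Now let $\varphi:S^{d-1}\to[0,1]$ be Lipschitz with $a:=\int\varphi\,d\sigma>0$. The sum of $\varphi(x/|x|)$ over $B_{2u}\setminus B_u$ is at least $cau^d$ for large $u$. Hence
$$
\sum_{n=n_1}^{n_2}r(n)^{d-1}\,\E\int\varphi\,d\mu_n^{f_V}\ge ku^d\big(ca-C\Theta^{-2}-o(1)\big).
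$$
Take $\Theta$ to be a large constant times $a^{-1/2}$, divide by $u^{2d-1}$, and let $u\to\infty$. By \eqref{eq:expect},
$$
\int\varphi\,\Phi_{f_V}\,d\sigma\ge c\Big(\int\varphi\,d\sigma\Big)^{3/2},
$$
where $c>0$ does not depend on $\varphi$. By dominated convergence, this inequality extends to indicator functions of Borel sets. Applied to $\{\Phi_{f_V}\le0\}$, it proves the assertion.
\end{proof}

{\bf Surface area.}
We can now prove \eqref{eq:new}.

\begin{Theorem}\label{thm:per}
For every $d\ge2$ there is a constant $p_d\in(2d\kappa_{d-1},\infty)$ such that, almost surely,
$$
\Per(A_n)=p_d\,r^{d-1}+O(r^{d-1-\gamma})\qquad\text{as }n\to\infty.
$$
\end{Theorem}

\begin{proof}
The function $f(A):=\ind{A}(0)\,\#\{y\sim0:y\notin A\}$ is a boundary function of range $1$, and $\Per(A)=\sum_xf(A-x)$. So \eqref{eq:main} with $\varphi=1$ and the Borel--Cantelli lemma give the expansion, with $p_d=\int\Phi_f\,d\sigma$.

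By Proposition~\ref{prop:pattern} with $K=1$ and $V=W\setminus\{0\}$, the set $A_n$ eventually has at least $cr^{d-1}$ holes consisting of a single site. Filling them reduces the surface area by $2d$ for each hole. Every lattice line in a coordinate direction that meets the filled set still contains at least two of its boundary edges. By Theorem~\ref{thm:JLS} there are $(d\kappa_{d-1}+o(1))r^{d-1}$ such lines. Hence $p_d\ge2d\kappa_{d-1}+2dc$.
\end{proof}

The numbers of inner and of outer boundary sites are also sums of boundary functions. They have expansions of the same form, with positive constants because they are comparable to $\Per(A_n)$.

\medskip
{\bf Holes and Betti numbers.}
For a finite set $A$, let $[A]\subset\R^d$ be the union of the closed unit cubes centred at its sites. Let $\beta_i(A)$ be the $i$-th Betti number of $[A]$ with rational coefficients. By Alexander duality, $\beta_i(A)$ equals the reduced Betti number of degree $d-1-i$ of $(\R^d\cup\{\infty\})\setminus[A]$, for $1\le i\le d-1$. In particular, $\beta_{d-1}(A)$ is the number of holes of $A$. Betti numbers are not local, so we will use \eqref{eq:main} with a range $K$ that grows with $n$.

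\begin{Theorem}\label{thm:betti}
For every $d\ge2$ and $1\le i\le d-1$ there is a constant $b_{d,i}\in(0,\infty)$ such that, almost surely,
$$
\beta_i(A_n)=b_{d,i}\,r^{d-1}+O\big(r^{d-1-\gamma/(d+2)}\big)\qquad\text{as }n\to\infty.
$$
\end{Theorem}

\begin{proof}
The function $f_K(A):=|W|^{-1}\beta_i(A\cap W)$ is a boundary function of range $K$, and it is bounded by $3^d$. We claim that, if $A$ contains a ball $B=B_u$, then
\begin{equation}\label{eq:cut}
\Big|\beta_i(A)-\sum_xf_K(A-x)\Big|\le C\,|A\setminus B|/K.
\end{equation}
The sum in \eqref{eq:cut} is the average of $\sum_{P\in\mathcal P}\beta_i(A\cap P)$ over the $|W|$ grids $\mathcal P$ of translates of $W$.

The set $[B]$ is star-shaped. Each nonempty $[B\cap P]$ is star-shaped with respect to the site of $P$ nearest to the origin. As $i\ge1$, we may therefore compute $\beta_i(A)$ from the cubical chain complex of the pair $([A],[B])$. Likewise we may compute $\sum_P\beta_i(A\cap P)$ from the direct sum of the complexes of the pairs $([A\cap P],[B\cap P])$.

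All generators of these two complexes are faces of unit cubes centred in $A\setminus B$. The generators that are not contained in a wall of the grid are the same in both complexes, with the same incidence numbers. Let $t$ be the number of sites of $A\setminus B$ adjacent to a wall. Then the boundary matrices of the two complexes agree after deleting $O(t)$ rows and columns, so their Betti numbers differ by $O(t)$. The average of $t$ over the grids is at most $C|A\setminus B|/K$, which proves \eqref{eq:cut}.

Put $c_K:=\int\Phi_{f_K}\,d\sigma$. By Theorem~\ref{thm:JLS}, \eqref{eq:cut} with $u=r-\log^2r$, and \eqref{eq:main}, we have w.o.p.
\begin{equation}\label{eq:betti}
\big|r^{1-d}\beta_i(A_n)-c_K\big|\le C\big(K^dr^{-\gamma}+K^{-1}\log^2r\big),\qquad K\le r^\gamma/(2d).
\end{equation}
For large $n$, let $K$ be the power of $2$ with $K^{d+1}\le r^\gamma<(2K)^{d+1}$. Every large power of $2$ arises in this way. With positive probability, \eqref{eq:betti} holds for both $K$ and $2K$. Hence $|c_K-c_{2K}|\le CK^{-1}\log^2K$. So $c_K$ converges along the powers of $2$ to a limit $b_{d,i}$, with an error of the same order. The expansion now follows from \eqref{eq:betti} and the Borel--Cantelli lemma.

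It remains to show that $b_{d,i}>0$. For $i=d-1$, this follows from the single-site holes found in the proof of Theorem~\ref{thm:per}. Otherwise $j:=d-1-i$ lies between $1$ and $d-2$. Take $K=2$ and
$$
V:=W\setminus\Big(\big(\{-1,0,1\}^{j+1}\setminus\{0\}\big)\times\{0\}^{d-1-j}\Big).
$$
The omitted sites lie in the hyperplane $x_d=0$ and away from the boundary of $W$, so $V$ is an enclosing pattern. Each occurrence of $V$ in $A_n$ yields a component of the complement of $[A_n]$ that is homotopy equivalent to $S^j$. Different occurrences yield different components. Thus $\beta_i(A_n)$ is at least the number of occurrences, and Proposition~\ref{prop:pattern} gives $b_{d,i}>0$.
\end{proof}

\begin{Remark}
The constants $p_d$ and $b_{d,i}$ are obtained as limits of expectations in the finite models \eqref{eq:Phi}, and we have no closed formula for them. The exponent $\gamma$ has not been optimized. The proof gives the densities $\Phi_f$ only as elements of $L^1(\sigma)$ and does not decide whether they are continuous.
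\end{Remark}

\end{document}
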